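\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{\normalsize\bfseries ELLIPTICITY ON QUANTUM FLAG MANIFOLDS AND\\
THE QUANTUM BOTT-BOREL-WEIL THEOREM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dolbeault (Bernstein-Gelfand-Gelfand) complexes of quantum homogeneous
vector bundles are shown to be elliptic on a natural scale of Sobolev spaces,
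for every simple Lie algebra, every parabolic subalgebra and every positive
$q\ne1$. The Borel-Weil theorem of Gover and Zhang is thereby extended to a
Bott-Borel-Weil theorem, with Hodge decomposition, for smooth, Sobolev and
distributional sections. The associated Dirac operators define equivariant
spectral triples on all quantum flag manifolds, and obey a Weyl law with an
explicit leading coefficient. In particular, the Dolbeault-Dirac operator of
every irreducible quantum flag manifold has compact resolvent.
\end{abstract}

\section{\normalsize INTRODUCTION}

The theorems of Borel, Weil and Bott \cite{Bott} locate the irreducible
representations of a compact Lie group in the cohomology of homogeneous vector
bundles over its flag manifolds. The theory has an algebraic part, the
computation of Lie algebra cohomology \cite{Kostant}, and an analytic part, the
ellipticity of the Dolbeault complex. For quantum groups the algebraic part has
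long been understood \cite{APW}. Gover and Zhang \cite{GZ} brought topology
into the problem. They defined quantum homogeneous vector bundles through
smooth sections taken in a compact quantum group of Woronowicz \cite{Wor}, and
determined the holomorphic sections, that is, the cohomology in degree zero.

Ellipticity has been much less accessible. The irreducible quantum flag
manifolds, which deform the compact Hermitian symmetric spaces, carry the
Dolbeault complex of Heckenberger and Kolb \cite{HK1} and the Dolbeault-Dirac
operator of Kr\"ahmer \cite{Kr,KTS}. Whether this operator has compact
resolvent was left open in \cite{Kr}. To our knowledge the question has been
settled only for projective spaces \cite{DS,DD,M1,DOS1} and in type $B_2=C_2$
\cite{M2,DOW}. The classical argument uses the Parthasarathy formula, whose
direct quantum analogue fails in general \cite{M3}. Outside the irreducible
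case, the closest analytic result is the Fredholm module which Voigt and
Yuncken \cite{VY} built from the Bernstein-Gelfand-Gelfand (BGG) complex of the
full flag manifold of $SU_q(3)$.

This paper supplies the analytic part for all quantum flag manifolds, all
finite dimensional inducing modules and all positive $q\ne1$. The results are
in Sections 3 and 4, and they lead up to Theorem \ref{BBW}. In subsection
\ref{sobolev} we construct Sobolev spaces from a quantum sub-Laplacian.
Ellipticity of the complexes of subsection \ref{bundles}, in every Sobolev
order, is Theorem \ref{elliptic}. Theorem \ref{weyl} shows that the associated
Dirac operator has compact resolvent, and gives the asymptotic distribution of
its eigenvalues. Theorem \ref{BBW} provides a Hodge decomposition and computes
the cohomology, in all degrees, for smooth, Sobolev and distributional
sections. Its first corollary is an equivariant spectral triple, in the sense
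of Connes \cite{Connes}, on every quantum flag manifold. The second answers
Kr\"ahmer's question, with eigenvalue bounds that are sharp up to a constant
factor.

We never compute the square of the Dirac operator. Instead we filter
$U_q(\g)$ by the order of differentiation along the flag manifold. The
associated graded algebra contains a finite sequence of sums of squares, each
central modulo an ideal built from the preceding ones. A power of each is
homotopic to zero on the complex, modulo the same ideal. The elliptic estimate
follows by induction along this sequence.

Section 2 fixes conventions, states the algebraic facts that we quote, and
constructs the sequence just mentioned. A closer comparison with earlier work,
including the sources of the method, follows the proof of Theorem \ref{BBW}.
Two elementary analytic lemmas are proved in the appendix.

\section{\normalsize QUANTUM GROUPS AND THEIR SYMBOL ALGEBRAS}

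\subsection{Quantized universal enveloping algebras}

\subsubsection{Generalities}

Let $\g$ be a complex simple Lie algebra with simple roots
$\alpha_1,\dots,\alpha_r$, positive roots $\Phi^+$, highest root $\gamma$ and
Weyl group $\cW$. Short roots have $(\alpha,\alpha)=2$. We write $\cP$ and
$\cP_+$ for the integral and the dominant integral weights, and $\rho$ for half
the sum of the positive roots. Throughout,
\[
q>0,\qquad q\neq1,\qquad Q=\max(q,q^{-1}).
\]
We follow the conventions of \cite{Jan}. The algebra $U=U_q(\g)$ has generators
$E_i$, $F_i$ and group-like generators $K_\mu$, $\mu\in\cP$, with
$K_\mu K_\nu=K_{\mu+\nu}$. They satisfy the quantum Serre relations and
\[
K_\mu E_i=q^{(\mu,\alpha_i)}E_iK_\mu,\quad
K_\mu F_i=q^{-(\mu,\alpha_i)}F_iK_\mu,\quad
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\]
where $K_i=K_{\alpha_i}$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. It is a Hopf
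$*$-algebra with
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\quad
\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\quad
E_i^*=K_iF_i,\quad K_\mu^*=K_\mu .
\]
The generators of \cite{GZ}, taken with parameter $q^{-1}$, are related to
these by $E_i=e_ik_i^{-1}$, $F_i=k_if_i$, $K_i=k_i^{-2}$. The different choice
of Cartan part has no effect on what follows. We write
$\ad(x)y=\sum x_{(1)}yS(x_{(2)})$. The subalgebra $U^+$ generated by the $E_i$
is an iterated Ore extension of $\C$ \cite[Chapter I.6]{BG}, so it is
Noetherian and of finite global dimension.

Finite dimensional modules are always assumed to be sums of weight spaces with
weights in $\cP$. Over $U$ they are unitary, with the classical characters.
The irreducible module of highest weight $\lambda$ is $W(\lambda)$. Dual
modules are written $V^\vee$, and $W(\lambda)^\vee\cong W(\lambda^\dagger)$.
For a subspace $X$ of $U$, the symbol $X^*$ means its image under the
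involution.

We need two of the central elements obtained from quantum traces
\cite{Dr}, \cite[6.20--6.25]{Jan}. For $\eta=\gamma$ and $\eta=\rho$ there is a
central element of the form
\begin{equation}\label{centre}
c_\eta=\sum_\mu\dim W(\eta)_\mu\,q^{2(\rho,\mu)}K_{2\mu}
+\sum u'^*K_{2\mu}u .
\end{equation}
The second sum is finite. In each of its terms $u,u'\in U^+$ have a common
weight $\beta\neq0$, and both $\mu$ and $\mu+\beta$ are weights of $W(\eta)$.
Since $W(\eta)$ is self-dual, $c_\eta$ acts on $W(\lambda)$ by the scalar
\begin{equation}\label{chi}
\chi_\eta(\lambda)=\sum_\mu\dim W(\eta)_\mu\,Q^{2(\lambda+\rho,\mu)}
\ \ge\ Q^{2(\lambda,\eta)} .
\end{equation}

\subsubsection{Parabolic subalgebras}

Fix a proper subset $\Theta$ of $\{1,\dots,r\}$. Let $L=U_q(\mathfrak l)$ be
generated by all $K_\mu$ and the $E_i,F_i$ with $i\in\Theta$. Its finite
dimensional modules are unitary, and $V_\nu$ denotes the irreducible one with
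highest weight $\nu$. Let $R=U_q(\mathfrak p)$ be generated by $L$ and $U^+$.
The finite dimensional irreducible $R$-modules are the $V_\nu$, with $E_j$
acting by zero for $j\notin\Theta$.

Define $\xi$ by $(\xi,\alpha_i)=0$ for $i\in\Theta$ and $(\xi,\alpha_j)=1$ for
$j\notin\Theta$. Then $6\xi\in\cP_+$. Put
\[
\deg\beta=(\xi,\beta),\qquad \kappa=\deg\gamma,\qquad
d=\#\{\beta\in\Phi^+ : \deg\beta>0\}.
\]
The classical flag manifold has complex dimension $d$, and it is irreducible
exactly when $\kappa=1$. The degree of weights gives a grading
$R=\bigoplus_{m\ge0}R_m$ with $R_0=L$.

Let $A=\bigoplus_m A_m\subset U^+$ be the subalgebra generated by
$A_1=\sum_{j\notin\Theta}\ad(L)E_j$, and let $L^+=L\cap U^+$. Then $A$ is stable
under $\ad(L)$, and multiplication gives isomorphisms
\begin{equation}\label{PBW}
R=A\otimes L=L\otimes A,\qquad U^+=A\otimes L^+=L^+\otimes A,\qquad
U=A^*\otimes R;
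\end{equation}
see \cite{Kebe} and \cite[\S3.2]{HK3}. Thus $U^+$ is free over $A$ on either
side, and consequently $A$ is Noetherian.

Let $\cW^\Theta$ be the set of $w\in\cW$ with $w^{-1}\alpha_i>0$ for all
$i\in\Theta$, and put $w.\lambda=w(\lambda+\rho)-\rho$. Heckenberger and Kolb
\cite[\S3.4]{HK2} proved that for each $\lambda\in\cP_+$, and each $q$ which is
not a root of unity, there is an exact sequence of $U$-modules
\begin{equation}\label{BGG}
0\to C_d\to\cdots\to C_0\to W(\lambda)\to0,\qquad
C_k=\bigoplus_{w\in\cW^\Theta,\ \ell(w)=k}U\otimes_RV_{w.\lambda}.
\end{equation}

\begin{lemma}\label{squares}
Every finite dimensional $\ad(L)$-submodule $X$ of $U$ has a basis $\{y_a\}$ of
weight vectors such that $\sum_ay_a^*y_a$ commutes with $L$.
\end{lemma}

\begin{proof}
Since $\ad(x)(y^*)=(\ad(S(x)^*)y)^*$, the space $X^*$ is also an
$\ad(L)$-submodule. Let $\{y_a^*\}$ be an orthonormal weight basis for an
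invariant inner product on it, and let $\pi$ be the matrix representation in
this basis. For $x\in L$,
\[
\ad(x)\sum_ay_a^*y_a=\sum_{a,b,c}\pi_{ba}(x_{(1)})\,\pi_{ac}(S(x_{(2)}))\,y_b^*y_c
=\epsilon(x)\sum_by_b^*y_b .
\]
An $\ad(L)$-invariant element commutes with $L$.
\end{proof}

\subsection{The symbol algebra}

Let $U_{\le s}$ be the span of the monomials in the generators which contain at
most $s$ of the letters $E_j,F_j$ with $j\notin\Theta$; it is zero for $s<0$.
Then $U_{\le0}=L$, each $U_{\le s}$ is $*$-stable, and
$U_{\le s}U_{\le t}=U_{\le s+t}$ for $s,t\ge0$. We call the associated graded
$*$-algebra
\[
B=\bigoplus_{s\ge0}B_s,\qquad B_s=U_{\le s}/U_{\le s-1},
\]
the {\em symbol algebra}. The class in $B_s$ of an element of $U_{\le s}$ is its
{\em symbol}, and will usually be denoted by the same letter.

Rewriting a monomial in triangular order never increases the number of counted
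letters. Hence $U_{\le s}=\bigoplus_{i+j\le s}A_i^*\otimes R_j$, and
\[
B_s=\bigoplus_{i+j=s}B_{i,j},\qquad B_{i,j}=A_i^*\otimes R_j .
\]
The weights of $B_{i,j}$ have degree $j-i$, so this is an algebra bigrading
and $B_{i,j}^*=B_{j,i}$. The algebra $B$ contains $R$ and $R^*$ and is generated
by them. In $B$, each $F_j$ with $j\notin\Theta$ commutes with $U^+$.

Put $K=K_{12\xi}$, a central element of $L$, and
\[
Y=\ad(R)K^{-1}=\ad(U^+)K^{-1}.
\]
The space $AK^{-1}$ is stable under every $\ad(E_i)$, so it contains $Y$. We
have
\begin{equation}\label{adK}
\ad(E_i)(E_i^nK^{-1})=\big(1-q^{n(\alpha_i,\alpha_i)-12\deg\alpha_i}\big)E_i^{n+1}K^{-1}.
\end{equation}
Thus a power of each $\ad(E_i)$ kills $K^{-1}$. The quotient of $U^+$ by a left
ideal containing a power of each $E_i$ is finite dimensional \cite[5.9]{Jan},
so $Y$ is finite dimensional. Write
\[
Y=\bigoplus_{m=0}^{m_0}Y_m,\qquad Y_m=Y\cap A_mK^{-1}.
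\]
Each $Y_m$ is $\ad(L)$-stable, and $\ad(E_j)Y_m\subset Y_{m+1}$ for
$j\notin\Theta$. By (\ref{adK}), $Y_1=A_1K^{-1}$; in particular all $A_m$ are
finite dimensional. For $1\le m\le m_0$ take a basis $\{y_a\}$ of $Y_m$ as in
Lemma \ref{squares}, and set
\[
z_m=K\sum_ay_a^*y_a\in U_{\le2m},\qquad \cI_m=BY_{\ge m}\subset B,\qquad
\cI_{m_0+1}=0 .
\]
The element $z_m$ is self-adjoint and commutes with $L$. Its symbol lies in
$B_{m,m}$.

\begin{lemma}\label{central}
The following hold in $B$.\\
i). $\cI_m=Y_{\ge m}B$, so $\cI_m$ is a two-sided ideal.\\
ii). $[R,z_m]\subset\cI_{m+1}$, and $z_m$ is central modulo
$\cI_{m+1}+\cI_{m+1}^*$.\\
iii). $\cI_1+\cI_1^*=\bigoplus_{s\ge1}B_s$.
\end{lemma}

\begin{proof}
As $Y_{\ge m}$ is $\ad(R)$-stable, the identities
$xy=\sum(\ad(x_{(1)})y)x_{(2)}$ and $yx=\sum x_{(2)}\ad(S^{-1}x_{(1)})y$ give
$RY_{\ge m}=Y_{\ge m}R$. Let $j\notin\Theta$ and $y\in Y$. Since
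$y\in U^+K^{-1}$, we have $F_jy=q^{-12}yF_j$ in $B$. This proves i).

Let $y\in Y_m$ have weight $\beta$. Then
$E_j^*y=q^{(\alpha_j,\beta)-12}yE_j^*$. Taking adjoints and using
$E_jK=q^{-12}KE_j$, we get $E_jKy^*=q^{-(\alpha_j,\beta)}Ky^*E_j$. Also
$E_jy=q^{(\alpha_j,\beta)}yE_j+\ad(E_j)y$. Therefore
\[
[E_j,Ky^*y]=q^{-(\alpha_j,\beta)}Ky^*\,\ad(E_j)y\in\cI_{m+1}.
\]
This gives $[R,z_m]\subset\cI_{m+1}$, and taking adjoints gives
$[R^*,z_m]\subset\cI_{m+1}^*$. Part iii) holds because $E_j\in\cI_1$ for all
$j\notin\Theta$.
\end{proof}

\subsection{Quantum groups}

Let $\cT=\bigoplus_{\lambda\in\cP_+}T^{(\lambda)}$ be the Hopf $*$-algebra
spanned by the matrix elements of the $W(\lambda)$. The Haar functional defines
the inner product $(f,g)=\int f^*g$ and the norm $\|f\|$. Left multiplication
is a $*$-representation of $\cT$ by bounded operators, and the completion of
$\cT$ in the operator norm is a $C^*$-algebra $\mathcal A_q$ contained in the
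Hilbert space completion. There are two commuting actions of $U$,
\[
(x\circ f)(y)=f(yx),\qquad (x\cdot f)(y)=f(S^{-1}(x)y).
\]
The action $\circ$ is a $*$-representation, and
$x\circ(fg)=\sum(x_{(1)}\circ f)(x_{(2)}\circ g)$. {\em We abbreviate
$x\circ f$ to $xf$.} The $T^{(\lambda)}$ are mutually orthogonal, and
\begin{equation}\label{PW}
T^{(\lambda)}\cong W(\lambda^\dagger)\otimes W(\lambda),
\end{equation}
with $\cdot$ acting on the first factor and $\circ$ on the second. By the
orthogonality relations \cite[Lemma 2]{GZ}, the inner product on (\ref{PW}) is a
tensor product of inner products.

The algebra $\cE_q$ of smooth functions \cite[\S3.1]{GZ} consists of the
$f\in\mathcal A_q$ such that, for all $x\in U$, the elements $x\circ f$ and
$x\cdot f$ exist in $\mathcal A_q$ and $f(x)$ is finite. These quantities are
defined as limits along sequences in $\cT$ converging to $f$.

\section{\normalsize QUANTUM HOMOGENEOUS VECTOR BUNDLES AND ELLIPTIC ESTIMATES}

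\subsection{Sobolev completions}\label{sobolev}

Take a basis $\{x_a\}$ of $A_1$ as in Lemma \ref{squares}. Define the
sub-Laplacian $\Box\in U_{\le2}$, and an operator $\Lambda$ on each finite
dimensional $U$-module and on $\cT$, by
\[
\Box=\sum_ax_a^*x_a,\qquad \Lambda=(1+\Box)^{1/2}.
\]
Both commute with $L$. For real $s$ put $\|v\|_s=\|\Lambda^sv\|$. An operator
$T$ has {\em order} $m$ if, for every real $s$, there is a constant $C_s$ with
$\|Tv\|_s\le C_s\|v\|_{s+m}$. Orders add under composition and are preserved by
taking adjoints.

For a finite set $\Sigma$ of irreducible $L$-modules, let $\cT_\Sigma$ be the
sum of the corresponding isotypic components of $\cT$. Elements of $L$ are
bounded on $\cT_\Sigma$. The space $X=A_1+A_1^*$ is $\ad(L)$-stable, so the
action map $X\otimes\cT_\Sigma\to\cT$ is $L$-linear. It follows that each
$u\in U$ maps $\cT_\Sigma$ into some $\cT_{\Sigma'}$.

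From now on $C$ denotes a positive constant. It may depend on $\g$, $\Theta$,
$q$, $\Sigma$ and on the operators and exponents which have been fixed, but not
on the vector being estimated or on $\lambda$. We write $a\asymp b$ for
$C^{-1}b\le a\le Cb$.

For an integer $s\ge0$ let $|v|_s$ be the maximum of $\|wv\|$ over all products
$w$ of at most $s$ of the elements $x_a,x_a^*$. Since $XL=LX$, these products
generate $U_{\le s}$ as a left $L$-module. Hence, for $v\in\cT_\Sigma$,
\begin{equation}\label{basic}
\|uv\|\le C|v|_s\quad(u\in U_{\le s}),\qquad
|(v,uv)|\le C|v|_s|v|_t\quad(u\in U_{\le s+t}).
\end{equation}
Taking $u=w^*w$ gives $|v|_j^2\le C|v|_{j-1}|v|_{j+1}$, and therefore
\begin{equation}\label{interp}
|v|_j\le C\,|v|_s^{j/s}\,|v|_0^{1-j/s},\qquad 0\le j\le s .
\end{equation}

Both of our a priori estimates will be proved by contradiction, with the
following device. Say that a sequence $(v_n)$ in $\cT_\Sigma$ is
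{\em concentrated at level $s$} if $|v_n|_s$ is bounded and $|v_n|_{s-1}\to0$.
By (\ref{basic}), the numbers $(v_n,uv_n)$ are then bounded for
$u\in U_{\le2s}$, and tend to zero for $u\in U_{\le2s-1}$. As $U$ has countable
dimension, we can pass to a subsequence along which they all converge. This
defines a {\em limit functional}
\[
\omega(u)=\lim_n\,(v_n,uv_n)
\]
on $B_{2s}$, which we extend by zero to the other components of $B$. It
satisfies $\omega(b^*)=\overline{\omega(b)}$.

Call $b\in B_s$ {\em null} if $\omega(b^*b)=0$. Equivalently, $\|uv_n\|\to0$ for
every $u\in U_{\le s}$ with symbol $b$. The null elements form a subspace, and
$\omega(B_sb)=0$ when $b$ is null. If a graded left ideal $\cI$ is generated in
degrees at most $s$, then $\cI\cap B_{2s}=B_s(\cI\cap B_s)$. For such an ideal,
therefore,
\begin{equation}\label{null}
\omega(\cI)=0\quad\Longleftrightarrow\quad \cI\cap B_s\ \text{consists of null elements}.
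\end{equation}

\begin{lemma}\label{descent}
Let $\omega$ be a limit functional of level $s\ge m_0$, and let $1\le m\le m_0$.
Suppose that $\omega(\cI_{m+1})=0$. Then $\omega(bz_mb')=\omega(bb'z_m)$ for all
$b,b'\in B$. If moreover $B_{s-2Nm}z_m^N$ is null for some $N\ge1$ with
$2Nm\le s$, then $\omega(\cI_m)=0$.
\end{lemma}

\begin{proof}
The functional also vanishes on $\cI_{m+1}^*$, so the first claim follows from
Lemma \ref{central}. Write $z=z_m$. By (\ref{null}), $\omega(Bz^N)=0$. If
$N\ge2$ and $b\in B_{s-2(N-1)m}$, then
\[
\omega\big((bz^{N-1})^*bz^{N-1}\big)=\omega(b^*b\,z^{2N-2})=0,
\]
because $2N-2\ge N$. So the hypothesis holds with $N-1$ in place of $N$, and
after finitely many steps $\omega(Bz)=0$. For $b\in B_{s-m}$ we now have
\[
\sum_a\omega\big((y_ab)^*y_ab\big)=\omega(b^*K^{-1}zb)=\omega(b^*K^{-1}bz)=0 .
\]
Thus $Y_mB_{s-m}$ is null. By Lemma \ref{central},
$\cI_m\cap B_s=Y_mB_{s-m}+(\cI_{m+1}\cap B_s)$, and (\ref{null}) completes the
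proof.
\end{proof}

\begin{theorem}\label{scale}
Every $u\in U_{\le m}$ has order $m$ on each $\cT_\Sigma$. For every integer
$s\ge0$ one has $|v|_s\asymp\|v\|_s$ on $\cT_\Sigma$.
\end{theorem}

\begin{proof}
Let $s-1$ be a positive multiple of $2\,m_0!$. We first show that
\begin{equation}\label{apriori1}
|v|_s\le C\big(|\Box v|_{s-2}+|v|_{s-1}\big),\qquad v\in\cT_\Sigma .
\end{equation}
Otherwise there is a sequence with $|v_n|_s=1$ along which the right hand side
tends to zero. It is concentrated at level $s$. Its limit functional $\omega$
is nonzero, and $\omega(B\Box)=0$ by (\ref{null}).

We prove $\omega(\cI_m)=0$ by descending induction, starting from
$\cI_{m_0+1}=0$. Assume $\omega(\cI_{m+1})=0$, and put $z=z_m$ and
$N=(s-1)/2m$. Then
\[
\sum_a\omega\big((x_az^N)^*x_az^N\big)=\omega(z^N\Box z^N)=\omega(z^{2N}\Box)=0,
\]
so $A_1z^N$ is null. If $b$ lies in $B_{1,0}$ or in $B_{0,1}$, then
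$b^*b\in B_{1,1}\subset B_1A_1$, and hence $\omega(z^Nb^*bz^N)=0$. So $B_1z^N$ is
null, and Lemma \ref{descent} gives $\omega(\cI_m)=0$. In the end $\omega$
vanishes on $\cI_1+\cI_1^*\supset B_{2s}$. This contradiction proves
(\ref{apriori1}).

Apply Lemma \ref{bernstein} of the appendix, with the operator $\Box$ and
$e=2$, to the span of finitely many eigenvectors of $\Lambda$ in $\cT_\Sigma$
with eigenvalues at most $t$. Since $s$ can be arbitrarily large, we obtain
$|v|_j\le C_jt^j\|v\|$ on this span for every $j$, with $C_j$ independent of $t$
and of the span. For $u\in U_{\le m}$ and even $N\ge0$ we have
$\Lambda^Nu\in U_{\le m+N}$, so
\[
\|\Lambda^Nuv\|\le C\,t^{m+N}\|v\| .
\]
The adjoint of $u:\cT_\Sigma\to\cT_{\Sigma'}$ is $u^*$ followed by the
orthogonal projection onto $\cT_\Sigma$, which commutes with $\Lambda$. It
therefore obeys the same bound. By Lemma \ref{dyadic}, $u$ has order $m$.

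In particular $|v|_s\le C\|v\|_s$. Conversely,
$\|v\|_s^2=(v,\Lambda^{2s}v)\le C|v|_s^2$ by (\ref{basic}).
\end{proof}

Next we record a rank one estimate. Let $v$ be a vector of weight $\mu$ in a
finite dimensional unitary $U$-module. Suppose that $v$ lies in a sum of
irreducible modules of dimension at most $l+1$ over the subalgebra generated by
$E_j,F_j,K_j^{\pm1}$. On each of these the eigenvalues of $F_jE_j$ are products
$[a]_{q_j}[b]_{q_j}$ with $a,b\ge0$ and $a+b\le l+1$. As $E_j^*=K_jF_j$, we get
\begin{equation}\label{sl2}
\|E_jv\|^2\le C\,q^{(\mu,\alpha_j)}\,Q^{l(\alpha_j,\alpha_j)/2}\,\|v\|^2 ,
\end{equation}
with $C$ independent of $l$ and $\mu$. Every weight $\mu'$ of $W(\lambda)$ has
$(\mu',\alpha_j)\le(\lambda,\gamma)$. In $W(\lambda)$, the exponent of $Q$ in
(\ref{sl2}) can therefore be replaced by $(\lambda,\gamma)$. Note that on
$\cP_+$ the function $(\lambda,\gamma)$ is comparable to the length of
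$\lambda$.

\begin{lemma}\label{growth}
Every eigenvalue $t$ of $\Lambda$ on $\cT_\Sigma\cap T^{(\lambda)}$ satisfies
\[
C^{-1}Q^{(\lambda,\gamma)/\kappa}\le t^2\le C\,Q^{(\lambda,\gamma)} .
\]
\end{lemma}

\begin{proof}
Each $x_a$ lies in $\sum_jL^+E_jL^+$, and $\cT_\Sigma$ has finitely many
weights. So the upper bound follows from (\ref{sl2}). For $\eta=\gamma$, each
weight $\beta$ in (\ref{centre}) has degree at most $2\kappa$. Hence
$c_\gamma\in U_{\le4\kappa}$. Applying Theorem \ref{scale} to an eigenvector
gives $Q^{2(\lambda,\gamma)}\le\chi_\gamma(\lambda)\le Ct^{4\kappa}$.
\end{proof}

\subsection{Quantum homogeneous vector bundles and Dolbeault complexes}
\label{bundles}

For a finite dimensional $L$-module $M$ put
\[
\Gamma(M)=\Hom_L(M,\cT),\qquad \Gamma_\lambda(M)=\Hom_L(M,T^{(\lambda)}),\qquad
\cE(M)=\Hom_L(M,\cE_q).
\]
An element $\zeta\in\cE_q\otimes V$ can be viewed as a linear map
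$V^\vee\to\cE_q$. The condition $x\circ\zeta=(\mathrm{id}\otimes S(x))\zeta$ then
says that this map commutes with $x$. Thus $\cE(V^\vee)$ is the space of smooth
sections, in the sense of \cite{GZ}, of the bundle induced by $V$. For an
$R$-module $V$, the holomorphic sections of \cite{GZ} form the space
$\mathcal O_q(V)=\Hom_R(V^\vee,\cE_q)$.

Choose any Hermitian inner product on $M$, with orthonormal basis $\{\be_a\}$.
For $\phi,\psi\in\Gamma(M)$ write $\phi^a=\phi(\be_a)$ and
$(\phi,\psi)=\sum_a(\phi^a,\psi^a)$. All components $\phi^a$ lie in one space
$\cT_\Sigma$. Operators commuting with $L$, such as $\Lambda$ and $z_m$, act on
$\Gamma(M)$ componentwise. Let $H^s(M)$ be the completion of $\Gamma(M)$ for
$\|\phi\|_s=\|\Lambda^s\phi\|$. The elements of $H^{-\infty}(M)=\bigcup_sH^s(M)$
will be called distributional sections.

\begin{proposition}\label{smooth}
$\cE(M)=\bigcap_sH^s(M)$.
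\end{proposition}

\begin{proof}
By Lemma \ref{growth}, it suffices to show that $f=\sum_\lambda f_\lambda$, with
$f_\lambda\in T^{(\lambda)}$, belongs to $\cE_q$ exactly when
$\|f_\lambda\|=O(Q^{-N(\lambda,\gamma)})$ for every $N$. If $f\in\cE_q$, then
$c_\gamma^N\circ f$ is square integrable and has components
$\chi_\gamma(\lambda)^Nf_\lambda$. The decay follows from (\ref{chi}).

Conversely, take the matrix elements $t^{(\lambda)}_{ij}$ in an orthonormal
weight basis. They have operator norm at most one. By the orthogonality
relations they are mutually orthogonal, and $\|t_{ij}^{(\lambda)}\|^{-1}$ grows
at most exponentially in $(\lambda,\gamma)$. So do $\dim W(\lambda)$ and, by
(\ref{sl2}), the norm of any fixed $x\in U$ on $W(\lambda)$. The assumed decay
therefore makes $\sum f_\lambda$, $\sum x\circ f_\lambda$ and
$\sum x\cdot f_\lambda$ converge absolutely in $\mathcal A_q$, and
$\sum f_\lambda(x)$ converge absolutely in $\C$.
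\end{proof}

Let $V$ be a finite dimensional $R$-module. We make $V^\vee$ a graded
$R$-module by placing the weight $\mu$ in degree $\lfloor\deg\mu\rfloor$, and
then shifting so that the lowest degree is zero. An {\em admissible resolution}
is a finite exact sequence of graded $R$-modules
\[
0\to\cdots\xrightarrow{\partial}P_1\xrightarrow{\partial}P_0\to V^\vee\to0,
\qquad P_k=R\otimes_LM_k=A\otimes M_k,
\]
in which each $M_k=\bigoplus_iM_{k,i}$ is a finite dimensional graded
$L$-module.

\begin{lemma}
Every $V^\vee$ has an admissible resolution.
\end{lemma}

\begin{proof}
Let $M_0$ be a graded $L$-complement to $A_{>0}V^\vee$ in $V^\vee$. Then
$R\otimes_LM_0\to V^\vee$ is onto. Its kernel is finitely generated over the
Noetherian algebra $A$, so the construction can be repeated. The result is the
minimal graded free resolution over $A$, whence $M_k\cong\Tor_k^A(\C,V^\vee)$.
This vanishes for large $k$, because a finite projective resolution of $V^\vee$
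over $U^+$ is also one over $A$.
\end{proof}

Fix an admissible resolution. As $\Gamma(M_k)=\Hom_R(P_k,\cT)$, the formula
$\dbar\phi=\phi\,\partial$ defines a complex
\begin{equation}\label{complex}
0\to\Gamma(M_0)\xrightarrow{\dbar}\Gamma(M_1)\xrightarrow{\dbar}\cdots\to0 ,
\end{equation}
which we call a {\em Dolbeault complex} of $V$. The same formula applies to
smooth sections, and the kernel of $\dbar$ on $\cE(M_0)$ is $\mathcal O_q(V)$.

There are two main examples. Twisting (\ref{BGG}) by the automorphism
$E_i\leftrightarrow F_i$, $K_\mu\mapsto K_{-\mu}$ gives an admissible resolution
of an irreducible $U$-module, and (\ref{complex}) is then the quantum BGG
complex. For the trivial module and $\kappa=1$, each $M_k$ is concentrated in
degree $k$, and (\ref{complex}) is the Dolbeault complex of Heckenberger and
Kolb; see \cite{HK3}, and \cite{KTS,Tan} for its description as a Koszul
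complex. Secondly, the tensor identity
$(R\otimes_LM)\otimes V^\vee\cong R\otimes_L(M\otimes V^\vee)$ turns the
resolution of the trivial module into one of $V^\vee$. This gives the complex
twisted by the bundle $V$.

Give $M=\bigoplus_kM_k$ any inner product for which the $M_{k,i}$ are mutually
orthogonal. Take the basis $\{\be_a\}$ homogeneous, and let $i_a$ be the degree
of $\be_a$. Then
\[
(\dbar\phi)^a=\sum_bu_{ab}\phi^b,\qquad u_{ab}\in A_{i_a-i_b}.
\]
The entries may have different orders. To balance them, define
$(\Xi\phi)^a=\Lambda^{k-i_a}\phi^a$ for $\phi\in\Gamma(M_k)$, and put
\[
\delta=\Xi\,\dbar\,\Xi^{-1},\qquad D=\delta+\delta^* .
\]
The adjoint exists because $\delta$ preserves the finite dimensional, mutually
orthogonal spaces $\Gamma_\lambda(M)$. By Theorem \ref{scale}, $\delta$ and $D$
have order one. By (\ref{PW}),
\begin{equation}\label{block}
\Gamma_\lambda(M)\cong W(\lambda^\dagger)\otimes\Hom_L(M,W(\lambda)),
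\end{equation}
and $\dbar$, $\Lambda$, $\Xi$ and $D$ act on the second factor only. They
therefore commute with the action $\cdot$ of $U$.

\subsection{Ellipticity}

The algebraic input for the elliptic estimate is the following homotopy
formula.

\begin{lemma}\label{homotopy}
Let $1\le m\le m_0$. For every sufficiently large $N$ there are operators
$h:\Gamma(M_k)\to\Gamma(M_{k-1})$ and $\varrho:\Gamma(M_k)\to\Gamma(M_k)$ with
\[
z_m^N=\dbar h+h\dbar+\varrho .
\]
They are given by matrices with entries
$h_{ab},\varrho_{ab}\in U_{\le2Nm+i_a-i_b}$, and the symbol of $\varrho_{ab}$ in
$B_{2Nm+i_a-i_b}$ lies in $\cI_{m+1}$.
\end{lemma}

\begin{proof}
Let $\mathfrak a=Y_{\ge m+1}KA$, a graded right ideal of $A$. Consider the
complex of $R$-modules
\[
\overline P=P/Y_{\ge m+1}P=(A/\mathfrak a)\otimes_AP .
\]
Its homology is $\Tor^A(A/\mathfrak a,V^\vee)$. This is finite dimensional, since
$V^\vee$ is finite dimensional and $A/\mathfrak a$ has a resolution by finitely
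generated free modules. So there is an integer $e$ such that the homogeneous
components of $\overline P$ of degree at least $e$ are exact complexes.

Since $B=A^*\otimes R$, we have
$(B/\cI_{m+1})\otimes_RP=A^*\otimes\overline P$. Because $B$ is bigraded,
$Z=A_{Nm}^*\otimes\overline P$ is a subcomplex of $R$-modules. We grade it by
its second factor. Its homogeneous components are finite dimensional, and it
is exact in degrees at least $e$. By Lemma \ref{central} ii),
\[
f:P\to Z,\qquad f(p)=z_m^N\otimes p,
\]
is an $R$-linear chain map. It raises degrees by $Nm$. Take $N$ so large that
$Nm+i_a\ge e$ for all $a$.

We construct $R$-linear maps $\sigma_k:P_k\to Z_{k+1}$ of degree $Nm$ with
$f=\partial\sigma+\sigma\partial$, beginning with $\sigma_{-1}=0$. Given
$\sigma_{k-1}$, the map $f-\sigma_{k-1}\partial$ sends $M_k$ to cycles of degree
at least $e$, and these are boundaries. By complete reducibility it lifts to a
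homogeneous $L$-linear map $M_k\to Z_{k+1}$. Its $R$-linear extension is
$\sigma_k$.

By complete reducibility again, lift $\sigma_k|_{M_k}$ to a homogeneous
$L$-linear map into $A_{Nm}^*\otimes P_{k+1}$, and extend this to a $U$-linear
map
\[
\tilde\sigma:U\otimes_RP_k\to U\otimes_RP_{k+1}.
\]
Filter $U\otimes_RP_k=U\otimes_LM_k$ by the subspaces
$\sum_bU_{\le t-i_b}\otimes\be_b$. The associated graded module is
$B\otimes_RP_k$. The map $\partial$ preserves the filtration, and $\tilde\sigma$
raises it by $2Nm$. So the element
\[
z_m^N\otimes\be_a-(\partial\tilde\sigma+\tilde\sigma\partial)(1\otimes\be_a)
\]
has filtration at most $2Nm+i_a$. By construction, its symbol maps to zero in
$(B/\cI_{m+1})\otimes_RP_k$. It can therefore be written
$\sum_b\varrho_{ab}\otimes\be_b$ with $\varrho_{ab}$ as stated. Now apply
$\phi\in\Gamma(M_k)=\Hom_U(U\otimes_LM_k,\cT)$ to this element, and put
$h\phi=\phi\,\tilde\sigma$.
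\end{proof}

\begin{theorem}\label{elliptic}
For every real $s$,
\[
\|(1+D^2)^{s/2}\psi\|\asymp\|\psi\|_s,\qquad\psi\in\Gamma(M).
\]
\end{theorem}

\begin{proof}
Let $s$ be a positive multiple of $2\,m_0!$. Take it so large that
$s\ge k-i_a$ whenever $\be_a\in M_k$, and that Lemma \ref{homotopy} applies
with exponent $s/m$ for every $m$. We claim that
\begin{equation}\label{apriori2}
\|\psi\|_s\le C\big(\|\delta\psi\|_{s-1}+\|\delta^*\psi\|_{s-1}+\|\psi\|_{s-1}\big).
\end{equation}
It suffices to prove this on each $\Gamma(M_k)$. If it fails there, choose
$\psi_n$ with $\|\psi_n\|_s=1$ for which the right hand side tends to zero.

Fix an integer $l\ge0$ with $l+k-i_a\ge0$ for all $\be_a\in M_k$. Put
\[
\phi_n=\Xi^{-1}\psi_n,\qquad v_n^a=\Lambda^{-2l}\phi_n^a,\qquad t_a=2l+k-i_a\ge0,
\]
so that $\psi_n^a=\Lambda^{t_a}v_n^a$. By Theorem \ref{scale}, the sequence
$(v_n^a)$ is concentrated at level $s+t_a$. Passing to a subsequence, we obtain
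limit functionals $\omega_a$, and
\begin{equation}\label{mass}
\sum_a\omega_a(\Box^{s+t_a})=\lim_n\|\psi_n\|_s^2=1 .
\end{equation}

We show by descending induction that all $\omega_a$ vanish on $\cI_m$. Assume
that they vanish on $\cI_{m+1}$. Put $z=z_m$ and $N=s/2m$, and apply Lemma
\ref{homotopy} to $z^{2N}$. By Theorem \ref{scale}, $h'=\Xi h\Xi^{-1}$ has
order $2s-1$. We have
\begin{equation}\label{pairing}
(\psi_n,\Xi z^{2N}\phi_n)
=(\delta^*\psi_n,h'\psi_n)+(\psi_n,h'\delta\psi_n)+(\psi_n,\Xi\varrho\phi_n).
\end{equation}
The first two terms on the right are bounded by
$C\|\delta^*\psi_n\|_{s-1}\|\psi_n\|_s$ and
$C\|\psi_n\|_s\|\delta\psi_n\|_{s-1}$. Both tend to zero.

For the third term, note that
\[
(\Xi\varrho\phi_n)^a=\sum_b\Lambda^{k-i_a}\varrho_{ab}\Lambda^{2l}v_n^b .
\]
The element $\varrho_{ab}\Lambda^{2l}$ of $U$ has filtration at most
$(s+i_a-k)+(s+t_b)$, and its symbol lies in the two-sided ideal $\cI_{m+1}$. As
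a left ideal, $\cI_{m+1}$ is generated in degrees at most $m_0\le s$. So
$\varrho_{ab}\Lambda^{2l}$ is a finite sum of products $u'u''$, where
$u'\in U_{\le s+i_a-k}$ and where $u''\in U_{\le s+t_b}$ has symbol in
$\cI_{m+1}$, possibly zero. By the induction hypothesis $\|u''v_n^b\|\to0$. By
Theorem \ref{scale}, $\Lambda^{k-i_a-s}u'$ is bounded. Hence
$\|\Xi\varrho\phi_n\|_{-s}\to0$, and the third term tends to zero as well.

The left hand side of (\ref{pairing}) equals
$\sum_a(v_n^a,\Lambda^{2(l+k-i_a)}z^{2N}\Lambda^{2l}v_n^a)$. Using the first part
of Lemma \ref{descent}, we conclude that
\[
0=\sum_a\omega_a\big(\Box^{l+k-i_a}z^{2N}\Box^l\big)
=\sum_a\omega_a\big(z^N\Box^{t_a}z^N\big)
=\lim_n\sum_a\|z^Nv_n^a\|_{t_a}^2 .
\]
By Theorem \ref{scale}, $B_{t_a}z^N$ is null for $\omega_a$. As $2Nm=s$, the
second part of Lemma \ref{descent} gives $\omega_a(\cI_m)=0$. This completes
the induction. Lemma \ref{central} iii) now forces every $\omega_a$ to vanish,
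contrary to (\ref{mass}). Thus (\ref{apriori2}) holds.

Let $\Lambda'=(1+D^2)^{1/2}$. The operators $\delta$ and $\delta^*$ commute with
$D^2=\delta\delta^*+\delta^*\delta$. They preserve the spectral subspace
$\Lambda'\le t$ of any finite sum of spaces $\Gamma_\lambda(M)$, and have norm at
most $t$ on it. Lemma \ref{bernstein}, with the norms $\|\cdot\|_j$ and $e=1$,
gives $\|\Lambda^j\psi\|\le C_jt^j\|\psi\|$ on this subspace, for every integer
$j\ge0$. On the other hand, $D$ has order one. So
$\|\Lambda'^j\psi\|\le C_jt^j\|\psi\|$ on the spectral subspace $\Lambda\le t$,
for every even $j\ge0$. By Lemma \ref{dyadic}, the identity map has order zero
in both directions between the scales defined by $\Lambda$ and $\Lambda'$.
\end{proof}

\subsection{The spectrum}

Theorem \ref{elliptic} reduces the spectrum of $D$ to that of $\Lambda$, up to
bounded factors. The latter is governed by classical tensor product
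multiplicities. Fix an irreducible $L$-module $V_\nu$. Let $n_\lambda(t)$ be the
number of eigenvalues at most $t$ of $\Lambda$ on $\Hom_L(V_\nu,W(\lambda))$,
counted with multiplicity. For a positive multiple $p$ of $6$ with
$p\xi+\nu\in\cP_+$, let $m_\lambda(p)$ be the multiplicity of $W(\lambda)$ in
$W(p\xi)^\vee\otimes W(p\xi+\nu)$.

\begin{proposition}\label{count}
There is a constant $C$, independent of $\lambda$ and $p$, such that
\[
n_\lambda(C^{-1}Q^p)\le m_\lambda(p)\le n_\lambda(CQ^p).
\]
\end{proposition}

\begin{proof}
Put $\zeta=p\xi+\nu$. Identify $\Hom_L(V_\nu,W(\lambda))$ with the space
$X_\lambda$ of vectors of weight $\nu$ in $W(\lambda)$ killed by all $E_i$,
$i\in\Theta$. Embedding $W(\lambda)$ in $T^{(\lambda)}$, we may use Theorem
\ref{scale} on $X_\lambda$, uniformly in $\lambda$.

The module $W(p\xi)^\vee\otimes W(\zeta)$ is generated by the tensor product of
a lowest and a highest weight vector. This vector has weight $\nu$. It is
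killed by $E_i$ for $i\in\Theta$, and by $E_j^{p_j+1}$ for $j\notin\Theta$, where
$p_j=2p/(\alpha_j,\alpha_j)$. Its images under $U$-linear maps to $W(\lambda)$
therefore form a subspace of $X_\lambda$ of dimension $m_\lambda(p)$. For $v$ in
this subspace, (\ref{sl2}) applies with
$l=2p_j+2(\nu,\alpha_j)/(\alpha_j,\alpha_j)$, and gives
$\|E_jv\|\le CQ^p\|v\|$. Since $x_a\in\sum_jL^+E_jL^+$ and $L^+$ acts on $v$ by
the co-unit, we get $\|\Lambda v\|\le CQ^p\|v\|$. The second inequality follows
from the minimax principle.

For the first, let $0<\varepsilon\le1$, and let $v$ be a unit vector in the
spectral subspace $\Lambda\le\varepsilon Q^p$ of $X_\lambda$. Let $v_+$ be a unit
highest weight vector of $W(p\xi)$. Put $\hat v=v\otimes v_+$ if $q>1$, and
$\hat v=v_+\otimes v$ if $q<1$. This vector has weight $\zeta$. For $u\in U^+$ of
weight $\beta$, the vector $u\hat v$ equals $uv\otimes v_+$ in the first case and
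$q^{p\deg\beta}v_+\otimes uv$ in the second.

Consider a term $u'^*K_{2\mu}u$ of the second sum in (\ref{centre}), with
$\eta=\rho$. Then $\deg\mu\ge-\deg\rho$ and $\deg(\mu+\beta)\le\deg\rho$. In both
cases it follows that
\[
|(\hat v,u'^*K_{2\mu}u\hat v)|\le C\,Q^{2p(\deg\rho-\deg\beta)}\,\|u'v\|\,\|uv\| .
\]
If $\deg\beta=0$, then $uv=0$. Otherwise Theorem \ref{scale} bounds $\|uv\|$ and
$\|u'v\|$ by $C(\varepsilon Q^p)^{\deg\beta}$. Hence
\begin{equation}\label{near}
(\hat v,c_\rho\hat v)\le\chi_\rho(\zeta)+C\varepsilon^2Q^{2p\deg\rho}.
\end{equation}

Formula (\ref{chi}) defines $\chi_\rho$ as a convex function of a real weight.
Let $s_i$ be the reflection in $\alpha_i$. The derivative of $\chi_\rho$ at
$\zeta$ in the direction $\alpha_i$ is
\[
2\log Q\sum_{(\mu,\alpha_i)>0}\dim W(\rho)_\mu\,(\mu,\alpha_i)
\big(Q^{2(\zeta+\rho,\mu)}-Q^{2(\zeta+\rho,s_i\mu)}\big).
\]
All terms of the sum are nonnegative, and the term $\mu=\rho$ is at least
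$(1-Q^{-2})Q^{2(\zeta+\rho,\rho)}$. By convexity,
\begin{equation}\label{gap}
\chi_\rho(\lambda')\ge\chi_\rho(\zeta)+C^{-1}Q^{2p\deg\rho}
\end{equation}
whenever $\lambda'-\zeta$ is a nonzero sum of simple roots.

If $\hat v$ were orthogonal to all highest weight vectors of weight $\zeta$, it
would lie in a sum of modules $W(\lambda')$ with such $\lambda'$. For
$\varepsilon$ small, independently of $\lambda$ and $p$, this is excluded by
(\ref{near}) and (\ref{gap}). So $v\mapsto\hat v$, followed by orthogonal
projection, embeds the spectral subspace into the space of highest weight
vectors of weight $\zeta$. The dimension of that space is the multiplicity of
$W(\zeta)$ in $W(\lambda)\otimes W(p\xi)$, which is $m_\lambda(p)$.
\end{proof}

\begin{theorem}\label{weyl}
The operator $D$ is essentially self-adjoint in $H^0(M)$. Its closure has
domain $H^1(M)$ and compact resolvent. On $\Gamma_\lambda(M)$,
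\begin{equation}\label{bounds}
C^{-1}Q^{(\lambda,\gamma)/\kappa}\le1+D^2\le C\,Q^{(\lambda,\gamma)} .
\end{equation}
As $t\to\infty$, the number of eigenvalues of $D$ in $[-t,t]$, counted with
multiplicity, is
\begin{equation}\label{law}
\dim M\ \Bigg(\prod_{\beta\in\Phi^+,\ \deg\beta>0}\frac{\deg\beta}{(\rho,\beta)}\Bigg)^{2}
\Big(\frac{\log t}{\log Q}\Big)^{2d}+O\big((\log t)^{2d-1}\big).
\end{equation}
\end{theorem}

\begin{proof}
The space $\Gamma(M)$ has an orthonormal basis of eigenvectors of $D$, so $D$ is
essentially self-adjoint. The domain and (\ref{bounds}) come from Theorem
\ref{elliptic} with $s=1$ and Lemma \ref{growth}. The lower bound in
(\ref{bounds}) shows that the resolvent is compact.

By (\ref{block}), the counting function of $\Lambda$ on $\Gamma(V_\nu)$ is
$\sum_\lambda n_\lambda(t)\dim W(\lambda)$. Let $c$ be the product inside the
brackets in (\ref{law}). The Weyl dimension formulas for $\g$ and $\mathfrak l$
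give
\[
\sum_\lambda m_\lambda(p)\dim W(\lambda)=\dim W(p\xi)\,\dim W(p\xi+\nu)
=c^2p^{2d}\dim V_\nu+O(p^{2d-1}).
\]
Apply Proposition \ref{count} with suitable values $p=\log t/\log Q+O(1)$, and
sum over the irreducible constituents of $M$. This proves (\ref{law}) for
$\Lambda$ on $\Gamma(M)$. By Theorem \ref{elliptic} and the minimax principle,
corresponding eigenvalues of $\Lambda$ and $(1+D^2)^{1/2}$ differ by a bounded
factor. This affects only the error term.
\end{proof}

\section{\normalsize QUANTUM BOTT-BOREL-WEIL THEOREM}

Let $V$ be a finite dimensional $R$-module, and fix an admissible resolution of
$V^\vee$. For real $s$ put
\[
\mathcal H^s_k=\bigoplus_iH^{s-i}(M_{k,i}).
\]
By Theorem \ref{scale}, $\dbar$ extends to a bounded map
$\mathcal H_k^s\to\mathcal H_{k+1}^s$. With Proposition \ref{smooth}, we obtain
complexes of polynomial, smooth, Sobolev and distributional sections,
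\begin{equation}\label{four}
\Gamma(M_\bullet)\subset\cE(M_\bullet)\subset\mathcal H^s_\bullet
\subset H^{-\infty}(M_\bullet).
\end{equation}
The second and the fourth carry the projective and the inductive limit topology
of the Sobolev spaces.

\begin{theorem}\label{BBW}
i). Each complex in (\ref{four}) is the direct sum of the finite dimensional
space $\Xi^{-1}\ker D\subset\Gamma(M)$, on which $\dbar=0$, and a contractible
subcomplex. One contracting homotopy, bounded on every $\mathcal H^s_\bullet$,
serves for all of them. In particular $\dbar$ has closed range on smooth,
Sobolev and distributional sections, and the four complexes have the same
cohomology $\mathrm H^k(V)$. This is a finite dimensional $U$-module under the
action $\cdot$, it does not depend on the resolution, and
$\mathrm H^0(V)=\mathcal O_q(V)$.

ii). Let $V$ be irreducible with lowest weight $\tilde\mu$. If $\rho-\tilde\mu$
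is orthogonal to a root, then $\mathrm H^k(V)=0$ for all $k$. Otherwise write
$-\tilde\mu=w.\lambda$ with $w\in\cW$ and $\lambda\in\cP_+$. Then
\[
\mathrm H^k(V)\cong
\begin{cases}W(\lambda^\dagger),&k=\ell(w),\\ 0,&k\ne\ell(w).\end{cases}
\]
\end{theorem}

\begin{proof}
By (\ref{bounds}), $\ker D$ lies in finitely many of the spaces
$\Gamma_\lambda(M)$. Let $\pi_0$ be the orthogonal projection onto it. Let $G$ be
zero on $\ker D$ and inverse to $D^2$ on the orthogonal complement. The nonzero
eigenvalues of $D^2$ are bounded away from zero, so $G$ has order $-2$ by
Theorem \ref{elliptic}. It commutes with $\delta$ and $\delta^*$. With
$\pi=\Xi^{-1}\pi_0\Xi$ and $g=\Xi^{-1}\delta^*G\,\Xi$ we therefore have
\[
1-\pi=\dbar g+g\dbar,\qquad \dbar\pi=\pi\dbar=0,\qquad g\pi=\pi g=0 .
\]
The map $\Xi$ is an isometry of $\mathcal H_k^s$ onto $H^{s-k}(M_k)$, and
$\delta^*G$ has order $-1$. So $g:\mathcal H^s_k\to\mathcal H^s_{k-1}$ is bounded
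for every $s$, as is $\pi$. The identities above thus hold in all four
complexes, and the range of $\dbar$ is the kernel of the continuous map
$1-\dbar g$.

The $P_k$ are projective among $R$-modules which are sums of finite dimensional
$L$-modules. Hence any two admissible resolutions are homotopy equivalent, and
give polynomial complexes with the same cohomology. This proves i).

By i) and (\ref{block}),
\begin{equation}\label{sum}
\mathrm H^k(V)\cong\bigoplus_{\lambda\in\cP_+}W(\lambda^\dagger)\otimes
\mathrm H^k\big(\Hom_R(P_\bullet,W(\lambda))\big).
\end{equation}
For the modules $C_j$ of (\ref{BGG}), let $C_j'$ be the space of conjugate
linear functionals on $C_j$ supported on finitely many weight spaces, with
action $(uf)(c)=f(u^*c)$. Since $W(\lambda)$ is unitary, we obtain an exact
sequence
\[
0\to W(\lambda)\to C_0'\to\cdots\to C_d'\to0 .
\]
Its terms are sums of finite dimensional $L$-modules. By (\ref{PBW}),
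$U\otimes_RV_\nu=R^*\otimes_LV_\nu$ as an $R^*$-module. So for every $R$-module
$X$ which is a sum of finite dimensional $L$-modules,
\[
\Hom_R(X,C_j')\cong\bigoplus_{w\in\cW^\Theta,\ \ell(w)=j}\Hom_L(X,V_{w.\lambda}).
\]
This is an exact functor of $X$. The functor $\Hom_R(P_k,-)=\Hom_L(M_k,-)$ is
also exact on such modules. The double complex $\Hom_R(P_\bullet,C'_\bullet)$
now shows that $\Hom_R(P_\bullet,W(\lambda))$ has the same cohomology as
$\Hom_R(V^\vee,C_\bullet')$.

If $V$ is irreducible, then $V^\vee\cong V_{-\tilde\mu}$. The last complex is
zero unless $-\tilde\mu=w.\lambda$ for some $w\in\cW^\Theta$. In that case it is
one dimensional, and lies in degree $\ell(w)$. A pair
$(w,\lambda)\in\cW\times\cP_+$ with $-\tilde\mu=w.\lambda$ exists exactly when
$\rho-\tilde\mu$ is orthogonal to no root, and it is then unique. Moreover
$w\in\cW^\Theta$, because $(\rho-\tilde\mu,\alpha_i)>0$ for $i\in\Theta$. Part
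ii) follows from (\ref{sum}).
\end{proof}

For smooth sections and $k=0$, part ii) is the Borel-Weil theorem of
\cite{GZ}. The algebraic computation following (\ref{sum}) is the quantum form
of Kostant's theorem \cite{Kostant}, and is not new. Bott's rule for derived
induction functors is due to Andersen, Polo and Wen \cite{APW}. For $\kappa=1$
and polynomial sections, the Dolbeault cohomology of line bundles in degree
zero was found in \cite{CDO}, and Tanisaki \cite{Tan} has recently treated all
bundles and all degrees. What is added here is part i), together with Theorems
\ref{scale}, \ref{elliptic} and \ref{weyl}. Besides the cases listed in the
introduction, earlier analytic results for $\kappa=1$ include the Fredholm
property after twisting by a negative line bundle \cite{DOS2}, and the spectrum
of the Laplacian on functions for quantum quadrics \cite{DG}.

Several ideas in the proofs have known sources. The induction along a central
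sequence is modelled on the theory of hypoelliptic operators on nilpotent
groups \cite{HN}. The balancing of orders by powers of a sub-Laplacian follows
the treatment of classical Rumin and BGG complexes \cite{Rumin,DH}. Lemma
\ref{homotopy} is a relative of the Casselman-Osborne lemma \cite{CO}. The
finite dimensionality of $Y$ is an instance of a theorem of Joseph and Letzter
\cite{JL}, and the commutation relations behind Lemma \ref{central} are of the
kind studied by Caldero \cite{Cal}. The first half of the proof of Proposition
\ref{count} uses the description of tensor product multiplicities in
\cite{PRV}.

We finish with two corollaries. Let $\cT^L$ be the $*$-algebra of
$L$-invariants in $\cT$, that is, of polynomial functions on the quantum flag
manifold. It acts on $\Gamma(M)$ by left multiplication of components, and this
extends to a $*$-representation on $H^0(M)$.

\begin{corollary}\label{triple}
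For every $\g$, $\Theta$ and $V$, the data $(\cT^L,H^0(M),D)$, graded by the
parity of $k$, form an even spectral triple. It is equivariant for the action
$\cdot$, and $(1+D^2)^{-\varepsilon}$ is of trace class for every
$\varepsilon>0$. Its equivariant index is $\sum_k(-1)^k[\mathrm H^k(V)]$. For
$V=\C$ the index is $1$, so the $K$-homology class is nonzero.
\end{corollary}

\begin{proof}
In view of Theorems \ref{weyl} and \ref{BBW}, it remains to show that each
$a\in\cT^L$ preserves $H^1(M)$ and has bounded commutator with $D$.

Let $b\in\cT$. Left multiplication by $b$ maps each $\cT_\Sigma$ into some
$\cT_{\Sigma'}$. Since $\Delta(U_{\le s})\subset U\otimes U_{\le s}$, we have
$|bv|_s\le C|v|_s$ for every integer $s\ge0$, and likewise for $b^*$. By Theorem
\ref{scale} and Lemma \ref{dyadic}, multiplication by $b$ has order zero. In
particular $a$ preserves $H^1(M)$.

Multiplication by $a$ commutes with $L$. For $j\notin\Theta$,
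\[
[E_j,a]v=(E_j\circ a)\,v,\qquad [F_j,a]v=(F_j\circ a)(K_j^{-1}\circ v).
\]
These commutators have order zero. By the Leibniz rule, $[u,a]$ has order $m-1$
for $u\in U_{\le m}$. In particular $[\Lambda^2,a]$ has order one.

The operator $T=[\Lambda,a]$ satisfies $\Lambda T+T\Lambda=[\Lambda^2,a]$. With
the dyadic projections $\Pi_i$ of the appendix, this gives
\[
\Pi_jT\,\Pi_i=\int_0^\infty e^{-\tau\Lambda}\,\Pi_j[\Lambda^2,a]\Pi_i\,e^{-\tau\Lambda}\,d\tau .
\]
Hence $\|\Pi_jT\Pi_i\|\le2^{-i}\|\Pi_j[\Lambda^2,a]\Pi_i\|$, and $T$ has order
zero by Lemma \ref{dyadic}. It follows that $[\Lambda^n,a]$ has order $n-1$ for
every integer $n$. Each entry of $\delta$ has the form $\Lambda^nu\Lambda^{n'}$,
with $n,n'$ integers, $u\in U_{\le m}$ and $n+m+n'=1$. So $[\delta,a]$ has order
zero, and so does $[\delta^*,a]=-[\delta,a^*]^*$.
\end{proof}

\begin{corollary}
Let $\kappa=1$, and consider the Heckenberger-Kolb Dolbeault complex, twisted by
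the bundle induced by any irreducible $V$. For any inner products on the
fibres, the Dolbeault-Dirac operator $\dbar+\dbar^*$ has compact resolvent and
defines an even spectral triple. On $\Gamma_\lambda(M)$, uniformly in $\lambda$,
\[
1+(\dbar+\dbar^*)^2\asymp Q^{(\lambda,\gamma)} .
\]
Its eigenvalues obey (\ref{law}) with $\dim M=2^d\dim V$.
\end{corollary}

\begin{proof}
Here $M_k$ is concentrated in degree $k$ and has dimension $\binom dk\dim V$.
Thus $\Xi=1$ and $D=\dbar+\dbar^*$. Apply Theorem \ref{weyl} and Corollary
\ref{triple}.
\end{proof}

Some authors use the inner product $\int gf^*$ in place of $\int f^*g$. By the
orthogonality relations, this changes only the inner products on $M$ and on the
first factor of (\ref{block}). The spectral statements hold equally in that
convention.

When $\Xi\ne1$, the operator $D$ involves powers of $\Lambda$, and we make no
claim about the unbalanced operator $\dbar+\dbar^*$. Nor do we claim
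equivariance under the Drinfeld double, which the Fredholm module of \cite{VY}
for $SU_q(3)$ possesses.

\section{\normalsize APPENDIX: TWO LEMMAS FROM CLASSICAL ANALYSIS}

The first lemma derives an inequality of Bernstein type from an a priori
estimate.

\begin{lemma}\label{bernstein}
Let $X$ be a finite dimensional space with norms $|\cdot|_0,\dots,|\cdot|_s$
satisfying (\ref{interp}). Let $t\ge1$ and $1\le e\le s$. Suppose that
endomorphisms $T_1,\dots,T_n$ of $X$ satisfy
\[
|T_iv|_0\le t^e|v|_0,\qquad |v|_s\le C\Big(\sum_i|T_iv|_{s-e}+|v|_{s-1}\Big).
\]
Then $|v|_j\le C't^j|v|_0$ for $0\le j\le s$. Here $C'$ depends only on $s$, $n$
and the constants in the hypotheses.
\end{lemma}

\begin{proof}
Let $\sigma^s$ be the maximum of $|v|_s/|v|_0$ over nonzero $v\in X$. By
(\ref{interp}), $|v|_j\le C\sigma^j|v|_0$. The hypotheses then give
$\sigma^s\le C(t^e\sigma^{s-e}+\sigma^{s-1})$. One of the two terms on the right
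is at least $\sigma^s/2$, and in either case $\sigma\le Ct$.
\end{proof}

The second is the usual almost orthogonality argument of Littlewood-Paley
theory. Let $X$ and $X'$ be inner product spaces spanned by eigenvectors of
symmetric operators $\Lambda\ge1$ and $\Lambda'\ge1$. For $i\ge0$, let $\Pi_i$
and $\Pi_i'$ be their spectral projections for the interval $[2^i,2^{i+1})$. As
before, $T:X\to X'$ has order $m$ if
$\|\Lambda'^sTv\|\le C_s\|\Lambda^{s+m}v\|$ for all real $s$.

\begin{lemma}\label{dyadic}
The operator $T$ has order $m$ if and only if, for every $N\ge0$,
\begin{equation}\label{offdiag}
\|\Pi_j'T\,\Pi_i\|\le C_N\,2^{im-N|i-j|}\qquad(i,j\ge0).
\end{equation}
This holds if $m\ge0$, $T$ has an adjoint $T^*:X'\to X$, and for all even
$N\ge0$
\[
\|\Lambda'^NT\,\Pi_i\|\le C_N2^{i(m+N)},\qquad
\|\Lambda^NT^*\Pi_j'\|\le C_N2^{j(m+N)}.
\]
\end{lemma}

\begin{proof}
We have $\|\Lambda^sv\|^2\asymp\sum_i4^{is}\|\Pi_iv\|^2$, and similarly in $X'$.
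If $T$ has order $m$, the choices $s=\pm N$ give (\ref{offdiag}). Conversely,
(\ref{offdiag}) with $N\ge|s|+1$ gives
\[
2^{js}\|\Pi_j'Tv\|\le C\sum_i2^{-|i-j|}\,2^{i(s+m)}\|\Pi_iv\|,
\]
and convolution with a summable sequence is bounded on $\ell^2$. In the last
assertion, the first bound gives (\ref{offdiag}) for $j\ge i$, and the second
gives it for $j\le i$.
\end{proof}

\end{document}
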